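\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\sL}{\mathsf L}
\newcommand{\fe}{\mathfrak e}
\newcommand{\one}{\mathbf 1}
\renewcommand{\d}{\mathrm d}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Capa}{\operatorname{Cap}}

\title{The law of the lattice free field above a hard wall in $d\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

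\begin{document}

\begin{abstract}
We study the Gaussian free field on $\Z^d$, $d\ge3$, conditioned to be nonnegative in the dilation by $N$ of a smooth domain or convex polytope $D$. Its height and the log-probability of the conditioning were found to leading order by Bolthausen, Deuschel and Zeitouni in 1995. We determine the mean height up to $o(1/\sqrt{\log N})$: its spatial profile is the solution of Liouville's equation $\Delta w=e^w$ that blows up on $\partial D$. We show that the centered field converges to a free field of squared mass $e^w$ in $D$, together with an independent massless Dirichlet field outside $D$. Finally, we compute the log-probability up to $o(N^{d-2})$, finding two further explicit terms.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix $d\ge3$. For $h:\Z^d\to\R$ write
\[
\sL h(x)=\sum_{y\sim x}(h_x-h_y)\,,\qquad \cE(h)=\sum_{\{x,y\}:\,x\sim y}(h_x-h_y)^2\,.
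\]
The lattice free field is the centered Gaussian field $(\phi_x)_{x\in\Z^d}$ of formal density $\exp(-\frac12\cE(\phi))$. We denote its law by $\P$, its covariance by $G=\sL^{-1}$, and set $g=G(0,0)$.

Throughout, $D\subset\R^d$ is a bounded connected open set which either has a smooth boundary and a connected complement, or is a convex polytope (for instance, a cube). A hard wall over $D$ is imposed by setting
\begin{equation}\label{eq:model}
D_N=N\overline D\cap\Z^d\,,\qquad \Omega_N=\{\phi_x\ge0\ \text{ for all } x\in D_N\}\,,\qquad \P_N^+=\P(\,\cdot\mid\Omega_N)\,.
\end{equation}
Let $\delta(x)$ be the distance from $x\in\R^d$ to $\R^d\setminus D$. The limit of $\P_N^+$ is described by the following objects.

\begin{definition}\label{def:w}
The Liouville profile of $D$ is the unique $w\in C^2(D)$ such that
\begin{equation}\label{eq:liouville}
\Delta w=e^w\ \text{ in } D\,,\qquad \sup_{x\in D}|w(x)+2\log\delta(x)|<\infty\,.
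\end{equation}
(Existence and uniqueness are included in the proof in \S\ref{sec:height}.) For a Brownian motion $B$ of generator $\Delta$, whose hitting time of $\partial D$ is $\zeta$, put
\begin{equation}\label{eq:cG}
\cG f(x)=E_x\int_0^\zeta f(B_t)\exp\Big(-\int_0^t (e^w\one_D)(B_s)\,\d s\Big)\,\d t\,.
\end{equation}
We denote by $\Xi$ the centered Gaussian process, indexed by $f\in C_c(\R^d)$, of covariance $\E[\Xi(f)\Xi(f')]=\int f'\,\cG f$.
\end{definition}

Thus $\Xi$ has covariance $(-\Delta+e^w)^{-1}$ in $D$, it is the Dirichlet free field in $\R^d\setminus\overline D$, and these two parts are independent.

We also need the equilibrium potential $u$ of $D$, which equals $1$ on $\overline D$, is harmonic elsewhere and vanishes at infinity. The measure $-\Delta u$ has a density $\fe\in L^2(\partial D)$ with respect to the surface measure $\d S$ (for polytopes, see \cite{Dah77}), and
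\[
\Capa(D)=\int|\nabla u|^2=\int_{\partial D}\fe\,\d S\,.
\]
Lastly, define $a_N>0$ by
\begin{equation}\label{eq:aN}
a_N^2=g\Big(4\log N+\log\log N+\log\frac{2}{\pi g^2}\Big)\,.
\end{equation}

\begin{theorem}\label{thm:1}
Fix $d\ge3$ and $D$ as above. The following hold as $N\to\infty$.
\begin{enumerate}[(a),leftmargin=*]
\item Locally uniformly in $x\in D$,
\[
\E_N^+\big[\phi_{\lfloor Nx\rfloor}\big]=a_N-\frac{g}{a_N}\big(w(x)+o(1)\big)\,.
\]
\item Under $\P_N^+$, the finite-dimensional distributions of
\[
\Xi_N(f):=N^{-\frac{d+2}2}\sum_{x\in\Z^d}f(x/N)\big(\phi_x-\E_N^+[\phi_x]\big)\,,\qquad f\in C_c(\R^d)\,,
\]
converge to those of $\Xi$.
\item The probability of the hard wall event satisfies
\begin{align*}
-\frac{\log\P(\Omega_N)}{gN^{d-2}}={}&\Capa(D)\Big(2\log N-\frac32\log\log N+2-\log\big(4\sqrt{2\pi}\,g\big)\Big)\\
&-2\int_{\partial D}\fe\log\fe\;\d S+o(1)\,.
\end{align*}
\end{enumerate}
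\end{theorem}

\begin{remark}
Deuschel and Giacomin \cite{DG99} proved that, under $\P_N^+$, the field $\phi-a(N)$ converges locally to $\P$ for some sequence $a(N)=(1+o(1))\sqrt{4g\log N}$. Part~(a) identifies this sequence as $\sqrt{4g\log N}+o(1)$. Part~(b) shows that the picture of a translated free field fails at the macroscopic scale, where the wall generates a mass.
\end{remark}

\begin{remark}
The $\log\log N$ terms in parts~(a) and~(c) correspond to different heights. In the bulk, the squared height is $g(4\log N+\log\log N+O(1))$. The cost in part~(c) is that of lifting the field to a height whose square is $g(4\log N-3\log\log N+O(1))$. In the proof, this lower height arises at $\partial D$, and the integral of $\fe\log\fe$ comes from an adjacent layer of width $N/\log N$.
\end{remark}

\begin{remark}
We do not treat $d=2$. Our proof relies on the variance of $\phi_x$ being produced, up to a polynomially small error, within distance $N^\kappa$ of $x$ for an arbitrarily small $\kappa>0$. This is false in the plane.
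\end{remark}

\subsection{Motivation and related works}\label{sec:lit}
An interface that is forbidden to cross a wall moves away from it in order to make room for its downward fluctuations. The rigorous study of this entropic repulsion began with Bricmont, El Mellouki and Fr\"ohlich \cite{BEF86} and Lebowitz and Maes \cite{LM87}; see \cite{Vel06} for a survey. For the free field in $d\ge3$, Bolthausen, Deuschel and Zeitouni \cite{BDZ95} proved, for the cube, that
\[
-\log\P(\Omega_N)=(2+o(1))\,g\Capa(D)\,N^{d-2}\log N\,,
\]
and that the conditioned field sits at height $(1+o(1))\sqrt{4g\log N}$. The local limit was then found in \cite{DG99}. Leading-order results were subsequently obtained for the planar field \cite{BDG01}, for random walls \cite{BG02} and for the membrane model \cite{Kur07}, among others, and much finer ones on the binary tree \cite{FHL24}. To our knowledge, for the original model \eqref{eq:model} no term beyond the leading one was known for either the height or the probability, and the scaling limit of the fluctuations had not been identified. Theorem~\ref{thm:1} settles these three questions.

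A related change of measure appears in the analysis by Dembo, Lubetzky and Zeitouni \cite{DLZ26} of area-tilted $(1+1)$-dimensional \textsc{sos} curves in a wedge. They use summation by parts to exchange the area tilt for a deterministic drift along the limit shape. After this change of measure, a tilt remains only where the limit shape touches the floor. The curves are controlled there by a monotone coupling, and elsewhere they decouple and are Gaussian. A related reduction of a curved floor to a linear potential is used by Ott and Velenik \cite{OV25}.

We use a similar change of measure in part~(c), with the limit shape given by $u$ and the remaining tilt by $\fe\,\d S$. For a Gaussian field the change of measure is the Cameron--Martin formula, which already underlies the lower bound of \cite{BDZ95}. Here we use it in both directions, so that an area tilt becomes a motion of the floor, and a shift of the field becomes a tilt. The transfer operator and the local limit theorem of \cite{DLZ26} are one-dimensional tools, and our proof rests on an equation for the mean and a convexity property.

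Three other ideas are borrowed. Deducing a central limit theorem from the convexity of a response function is a classical use of the GHS inequality in ferromagnets (see \cite{Ell85}). The interior bounds for \eqref{eq:liouville} are those of Keller \cite{Kel57} and Osserman \cite{Oss57}. The boundary layer in part~(c) is evaluated by the method of Modica \cite{Mod87} for phase transitions with a contact energy.

\subsection{Proof outline}
The main difficulty is that the profile in part~(a) has size $1/\sqrt{\log N}$, and the fluctuations in part~(b) affect $\log\P(\Omega_N)$ only at order $1$. Both are far below the resolution of large deviation estimates. We therefore work with the conditional mean $m$.

In \S\ref{sec:tilt}, the change of measure shows that $\sL m_x$ is the density of $\phi_x$ at the floor. The key step, Proposition~\ref{prop:mf}, is that this density agrees, up to a polynomially small relative error, with that of a Gaussian variable of mean $m_x$ and variance $g$. This closes the equation for $m$. The upper and lower bounds on the density are given in \S\ref{sec:tools}. There we also show that the dynamics which makes $m$ monotone in the floor makes it convex as well. These tools are combined in \S\ref{sec:mf}.

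In \S\ref{sec:pf}, part~(a) follows from the equation for $m$ by barrier arguments. For part~(b), we linearize the equation in an area tilt. This is accurate only for tilts much stronger than those relevant to the central limit theorem, and convexity transfers the result to the weaker ones. Part~(c) is obtained by raising the floor continuously, and then solving a variational problem in which the tilt acts on $\partial D$ alone.

Constants $c,C\in(0,\infty)$ may change from line to line. They depend on $d$, $D$ and any other fixed parameters, but not on $N$, which is taken large. We freely use the bounds (see \cite[Ch.~4]{LL10})
\begin{equation}\label{eq:green}
G(x,y)\asymp(1+|x-y|)^{2-d}\,,\qquad |G(x,y)-G(x',y)|\le C(1+|x-y|)^{1-d}\quad(x'\sim x)\,.
\end{equation}

\section{Change of measure and the contact density}\label{sec:tilt}

We need to let the floor vary. Let $p_v(s)=(2\pi v)^{-1/2}e^{-s^2/(2v)}$, and put
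\[
p=p_g\,,\qquad U(s)=\int_s^\infty p(r)\,\d r\,.
\]

\begin{definition}\label{def:floor}
For a floor $\tau:D_N\to\R$, write $\{\phi\ge\tau\}$ for the event that $\phi_x\ge\tau_x$ for all $x\in D_N$, and let $\P^\tau=\P(\,\cdot\mid\phi\ge\tau)$. The mean, the gap and the contact density are
\[
m^\tau_x=\E^\tau[\phi_x]\,,\qquad \gamma_x^\tau=m_x^\tau-\tau_x\,,\qquad \mu_x^\tau=-\frac{\partial}{\partial\tau_x}\log\P(\phi\ge\tau)\,.
\]
The last two are defined for $x\in D_N$, and we set $\mu^\tau=0$ off $D_N$.
\end{definition}

Note that $\gamma_x^\tau>0$, and that $\mu^\tau_x$ is the density of $\phi_x$ under $\P^\tau$ at the left endpoint $\tau_x$ of its support. We write $\langle\cdot,\cdot\rangle$ for the inner product of $\ell^2(\Z^d)$.

\begin{lemma}\label{lem:tilt}
Let $f$ be finitely supported. Under the probability measure proportional to $e^{\langle f,\phi\rangle}\,\d\P^\tau$, the field $\phi-Gf$ has law $\P^{\tau-Gf}$. Moreover,
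\begin{equation}\label{eq:mGmu}
m^\tau=G\mu^\tau\,.
\end{equation}
\end{lemma}

\begin{proof}
By the Cameron--Martin formula, for bounded measurable $F$,
\[
\E\big[F(\phi)e^{\langle f,\phi\rangle};\,\phi\ge\tau\big]=e^{\frac12\langle f,Gf\rangle}\,\E\big[F(\phi+Gf);\,\phi\ge\tau-Gf\big]\,.
\]
This is the first claim. For the second, take $F=1$ and $f=s\one_x$, and differentiate the logarithm of both sides at $s=0$.
\end{proof}

By \eqref{eq:mGmu}, the function $m^\tau$ is nonnegative and superharmonic, is harmonic off $D_N$, and vanishes at infinity. Further, for every $b\ge0$,
\begin{equation}\label{eq:level}
\max_x m_x^\tau\le b+CN^2\max\{\mu_x^\tau:\,m_x^\tau>b\}\,,
\end{equation}
where the maximum of the empty set is $0$. Indeed, the potential of $\mu^\tau\one_{\{m^\tau\le b\}}$ attains its maximum on the support of this charge, so it is at most $b$. The potential of the remaining charge is bounded using $G\one_{D_N}\le CN^2$.

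\begin{definition}\label{def:adm}
A floor $\tau$ is $K$-admissible if, for all $x,y\in D_N$,
\[
-K\sqrt{\log N}\le\tau_x\le K\qquad\text{and}\qquad|\tau_x-\tau_y|\le K|x-y|/N\,.
\]
\end{definition}

The next two results, proved in \S\ref{sec:mf}, reduce Theorem~\ref{thm:1} to statements about a deterministic equation.

\begin{proposition}\label{prop:mf}
Fix $K$. Uniformly over $K$-admissible floors $\tau$,
\begin{equation}\label{eq:apriori}
\max_{\Z^d}m^\tau\le C\sqrt{\log N}\,,\qquad \min_{D_N}\gamma^\tau\ge c\sqrt{\log N}\,,\qquad\max_{x\sim x'}|m_x^\tau-m_{x'}^\tau|\le N^{-c}\,,
\end{equation}
and for all $x\in D_N$,
\begin{equation}\label{eq:mf}
\sL m^\tau(x)=\mu_x^\tau=p(\gamma^\tau_x)\big(1+O(N^{-c})\big)\,.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:J}
Let $J(h)=\frac12\cE(h)+\sum_{x\in D_N}U(h_x)$, and let $m^0$ be the mean for $\tau\equiv0$. Then
\begin{equation}\label{eq:PJ}
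-\log\P(\Omega_N)=J(m^0)+O(N^{d-2-c})\,.
\end{equation}
Moreover, for fixed $K$, if $h$ vanishes at infinity and $0\le h\le K\sqrt{\log N}$ on $D_N$, then
\begin{equation}\label{eq:nearmin}
J(m^0)\le J(h)+O(N^{d-2-c})\,.
\end{equation}
\end{proposition}

\section{Tools: ordering, convexity and one-site bounds}\label{sec:tools}

As in \cite[Lem.~3.1]{DLZ26}, we compare different floors by coupling dynamics. We use a Langevin dynamics because its drift is convex.

\begin{lemma}\label{lem:convex}
For each $x\in\Z^d$, the map $\tau\mapsto m_x^\tau$ is nondecreasing and convex, and $|m_x^\tau-m_x^{\tau'}|\le\|\tau-\tau'\|_\infty$.
\end{lemma}

\begin{proof}
Off $D_N$, the value $m_x^\tau$ is a combination of the values on $D_N$ with fixed nonnegative weights of sum at most $1$. So we may assume that $x\in D_N$.

Let $A$ be the inverse of the matrix $(G(x,y))_{x,y\in D_N}$. Then $Ah=\sL\bar h$ on $D_N$, where $\bar h$ is the harmonic extension of $h$ that vanishes at infinity. Hence $A_{xy}\le0$ for $x\ne y$, and $A\one\ge0$. For $\beta>0$, consider the equation in $\R^{D_N}$
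\[
\d Y^\tau_t=\big(-AY_t^\tau+\beta(\tau-Y_t^\tau)_+\big)\,\d t+\sqrt2\,\d W_t\,,\qquad Y^\tau_0=0\,,
\]
with one Brownian motion $W$ for all $\tau$. The drift is Lipschitz, and each of its coordinates is nondecreasing in the other coordinates of $Y$. After subtracting the noise, the comparison principle for cooperative systems of ordinary differential equations thus applies. The following processes are supersolutions of the equation with floor $\tau$:
\begin{itemize}
\item $Y^{\tau'}$, when $\tau'\ge\tau$;
\item $Y^{\tau-b}+b$ for a constant $b\ge0$, since $A\one\ge0$;
\item $\lambda Y^{\tau'}+(1-\lambda)Y^{\tau''}$, when $\tau=\lambda\tau'+(1-\lambda)\tau''$ with $\lambda\in[0,1]$, since $s\mapsto s_+$ is convex.
\end{itemize}
Each of them therefore dominates $Y^\tau$, and so $\tau\mapsto E[Y_t^\tau(x)]$ has the three stated properties.

The drift is minus the gradient of the uniformly convex function $\frac12\langle y,Ay\rangle+\frac\beta2\sum_x(\tau_x-y_x)_+^2$. As $t\to\infty$, the mean of $Y_t^\tau$ thus converges to that of the corresponding Gibbs measure. As $\beta\to\infty$, the latter converges to $m^\tau$.
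\end{proof}

In the rest of this section we drop the superscript $\tau$ from $m,\gamma,\mu$. By the Brascamp--Lieb inequality \cite{BL76}, conditioning a Gaussian vector on a convex set does not increase the variance of a linear functional. By Lemma~\ref{lem:tilt}, this applies also after any linear tilt. Integrating twice in the strength of the tilt, we get for finitely supported $f$ that
\begin{equation}\label{eq:BL}
\Var^\tau\langle f,\phi\rangle\le\langle f,Gf\rangle\,,\qquad\E^\tau\big[e^{\langle f,\phi-m\rangle}\big]\le e^{\frac12\langle f,Gf\rangle}\,.
\end{equation}

\begin{lemma}\label{lem:upper}
There are $C,\gamma_0<\infty$, depending only on $d$, such that for any $\tau$ and any $x\in D_N$ with $\gamma_x\ge\gamma_0$,
\[
\mu_x\le\big(1+Ce^{-\gamma_x^2/(4g)}\big)\,p(\gamma_x)\,.
\]
\end{lemma}

\begin{proof}
Let $\rho$ be the density of $\phi_x-\tau_x$ on $[0,\infty)$ under $\P^\tau$. By Pr\'ekopa's theorem on marginals of log-concave functions \cite{Pre73}, the function $s\mapsto\P(\phi\ge\tau\mid\phi_x=\tau_x+s)$ is log-concave. Hence $\log\rho(s)+s^2/(2g)$ is concave.

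For $b\in\R$, let $\rho_b(s)=p(s-b)/(1-U(b))$ for $s\ge0$. This probability density has mean $b+g\rho_b(0)$, which increases from $0$ to $\infty$ with $b$. Choose $b$ so that this mean is $\gamma_x$, the mean of $\rho$. We claim that
\[
\mu_x=\rho(0)\le\rho_b(0)\,.
\]
Otherwise, since $\log(\rho/\rho_b)$ is concave, the set $\{\rho>\rho_b\}$ is an interval $[0,s_0)$, with $s_0<\infty$ because both are probability densities. Then $\int(s-s_0)(\rho-\rho_b)\,\d s<0$, contradicting the equality of the means.

For large $\gamma_x$ we have $0\le\gamma_x-b=g\rho_b(0)\le2gp(b)\le1$. Thus
\[
\rho_b(0)\le\frac{p(\gamma_x)}{1-U(\gamma_x-1)}\exp\big(2\gamma_x\,p(\gamma_x-1)\big)\,,
\]
which gives the bound.
\end{proof}

For a finite set $\Lambda\ni x$, let $G_\Lambda$ be the Green function of $\sL$ with zero boundary values off $\Lambda$, and let $\cF_\Lambda=\sigma(\phi_y:y\notin\Lambda)$. Put
\[
g_\Lambda=G_\Lambda(x,x)\,,\qquad\theta_y=G_\Lambda(x,y)/g_\Lambda\,,\qquad\eta=\E[\phi_x\mid\cF_\Lambda]\,.
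\]
Here $\eta$ is the average of $\phi$ under the exit distribution from $\Lambda$ of a simple random walk started at $x$. Since $\sL m=\mu$, and by \eqref{eq:BL},
\begin{equation}\label{eq:eta}
\E^\tau[\eta]=m_x-G_\Lambda\mu(x)\,,\qquad\Var^\tau(\eta)\le\Var(\eta)=g-g_\Lambda\,.
\end{equation}

\begin{lemma}\label{lem:lower}
For any $\tau$, any $x\in D_N$ and any finite $\Lambda\ni x$,
\begin{equation}\label{eq:lower}
\mu_x\ge\E^\tau\Big[p_{g_\Lambda}(\eta-\tau_x)\,;\ \phi_y-\tau_y\ge\theta_y(\phi_x-\tau_x)\ \text{ for all }y\in\Lambda\cap D_N\Big]\,.
\end{equation}
In particular, if $\mu_x\le1$ then
\begin{equation}\label{eq:crude}
\mu_x\ge c\,e^{-d(\gamma_x+1)^2}\,.
\end{equation}
\end{lemma}

\begin{proof}
Under $\P$ and given $\cF_\Lambda$, the variable $\phi_x$ is Gaussian of mean $\eta$ and variance $g_\Lambda$. Moreover, $\widetilde\phi=\phi-\theta(\phi_x-\tau_x)$ has the law of the field further conditioned on $\phi_x=\tau_x$. Let $S$ be the set of configurations that are at least $\tau$ on $\Lambda\cap D_N$. Under $\P^\tau$, the conditional density of $\phi_x$ at $\tau_x$ given $\cF_\Lambda$ is then
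\[
p_{g_\Lambda}(\eta-\tau_x)\,\frac{\P(\widetilde\phi\in S\mid\cF_\Lambda)}{\P(\phi\in S\mid\cF_\Lambda)}\ \ge\ p_{g_\Lambda}(\eta-\tau_x)\,\P^\tau(\widetilde\phi\in S\mid\cF_\Lambda)\,,
\]
where we intersected the event in the numerator with $\{\phi\in S\}$. Averaging under $\P^\tau$ yields \eqref{eq:lower}.

For $\Lambda=\{x\}$ we have $g_\Lambda=1/(2d)$, and the event in \eqref{eq:lower} always occurs. By Jensen's inequality and \eqref{eq:eta},
\[
\mu_x\ge\sqrt{d/\pi}\,\exp\Big(-d\big(\gamma_x-\tfrac{\mu_x}{2d}\big)^2-dg\Big)\,,
\]
which implies \eqref{eq:crude}.
\end{proof}

\section{The equation for the mean}\label{sec:mf}

\begin{proof}[Proof of Proposition~\ref{prop:mf}]
We again omit the superscript $\tau$.

\smallskip\noindent{\bf I. Upper bound on the mean.} Take $b=K+3\sqrt{g\log N}$. If $x\in D_N$ and $m_x>b$, then $\gamma_x\ge3\sqrt{g\log N}$, and so $\mu_x\le N^{-4}$ by Lemma~\ref{lem:upper}. The first bound in \eqref{eq:apriori} now follows from \eqref{eq:level}. In particular, $\gamma\le C\sqrt{\log N}$.

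\smallskip\noindent{\bf II. Lower bound on the gap.} Let $u_N(x)$ be the probability that a simple random walk from $x$ ever visits $D_N$, and let $x_0$ minimize $m$ over $D_N$. Since $m$ is nonnegative and superharmonic, $m\ge m_{x_0}u_N$ on $\Z^d$, with equality at $x_0$. Therefore
\[
\mu_{x_0}=\sL m(x_0)\le m_{x_0}\,\sL u_N(x_0)\,.
\]
Now $\sL u_N(x_0)$ is $2d$ times the probability that the walk from $x_0$ never returns to $D_N$. As $D$ satisfies a uniform interior cone condition, for $C\le r\le cN$ the set $D_N$ contains a lattice ball of radius $cr$ within the shell $\{r\le|x-x_0|\le2r\}$. From any point at distance about $r$ from $x_0$, the walk hits this ball before reaching distance $4r$ with probability at least $c$. Applying this with $r=4^k$, over the $c\log N$ available values of $k$, gives $\sL u_N(x_0)\le N^{-c}$.

Hence $\mu_{x_0}\le N^{-c}$, and \eqref{eq:crude} forces $\gamma_{x_0}\ge c\sqrt{\log N}$. Since $\tau$ has bounded oscillation, $\gamma\ge\gamma_{x_0}-C$ on $D_N$, which is the second bound in \eqref{eq:apriori}. By Lemma~\ref{lem:upper}, we deduce the upper bound in \eqref{eq:mf}, and also that
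\begin{equation}\label{eq:mu-small}
\max_x\mu_x\le N^{-c_1}\qquad\text{for some } c_1>0\,.
\end{equation}

\smallskip\noindent{\bf III. Gradient bound.} Let $x\sim x'$ and $R=N^{c_1/2}$. By \eqref{eq:mGmu} and \eqref{eq:green}, splitting the sum at $|y-x|=R$,
\[
|m_x-m_{x'}|\le C\sum_y(1+|x-y|)^{1-d}\mu_y\le CRN^{-c_1}+CR^{-1}m_x\le N^{-c_2}
\]
for some $c_2>0$. This completes the proof of \eqref{eq:apriori}.

\smallskip\noindent{\bf IV. Lower bound on the contact density.} Fix $x\in D_N$. We apply \eqref{eq:lower} to the lattice ball $\Lambda$ of radius $L=N^\kappa$ around $x$, where $0<\kappa<\min(c_1/3,c_2/2,1/2)$. By \eqref{eq:green} and \eqref{eq:mu-small},
\[
0\le g-g_\Lambda\le CL^{2-d}\le C/L\,,\qquad0\le G_\Lambda\mu(x)\le CL^2N^{-c_1}\le C/L\,.
\]
By \eqref{eq:eta} and Chebyshev's inequality, we thus have $|\eta-\tau_x-\gamma_x|\le L^{-1/4}$ with $\P^\tau$-probability at least $1-CL^{-1/2}$. On this event, as $\gamma_x\le C\sqrt{\log N}$,
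\[
p_{g_\Lambda}(\eta-\tau_x)=p(\gamma_x)\big(1+O(L^{-1/4}\log N)\big)\,.
\]

It remains to bound the probability of the event in \eqref{eq:lower}. The constraint at $y=x$ is void. For $y\ne x$, the coefficient $\theta_y$ is the probability that a walk from $y$ hits $x$ before leaving $\Lambda$. It is therefore at most the return probability $\theta_\star<1$ of the simple random walk. By Step~III and admissibility, $|\gamma_y-\gamma_x|\le1$ for all $y\in\Lambda\cap D_N$. Hence the event in \eqref{eq:lower} occurs whenever
\[
|\phi_y-m_y|\le\tfrac13(1-\theta_\star)\gamma_x\qquad\text{for all }y\in\Lambda\,.
\]
By \eqref{eq:BL} and Step~II, this fails with probability at most $CL^de^{-c\gamma_x^2}\le CL^dN^{-c_3}$, where $c_3>0$ does not depend on $\kappa$. Taking also $\kappa<c_3/(2d)$ gives the lower bound in \eqref{eq:mf}.
\end{proof}

We record one consequence. By \eqref{eq:green}, for $x\in D_N$ we have $m^\tau_x\ge cN^{2-d}\sum_y\mu^\tau_y$. So for admissible $\tau$,
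\begin{equation}\label{eq:Q}
Q^\tau:=\sum_y\mu_y^\tau\le CN^{d-2}\sqrt{\log N}\,.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:J}]
Let $T=3\sqrt{gd\log N}$, and consider the constant floors $\tau\equiv t$ for $t\in[-T,0]$. They are all admissible, and by Definition~\ref{def:floor},
\[
-\frac{\d}{\d t}\log\P(\phi\ge t)=Q^t\,.
\]
Set $j(t)=\frac12\cE(m^t)+\sum_{x\in D_N}U(m_x^t-t)$. With $A$ as in the proof of Lemma~\ref{lem:convex}, we have $\cE(m^t)=\langle m^t,Am^t\rangle$ and $Am^t=\mu^t$ on $D_N$. That lemma also gives $|\partial_tm^t|\le1$. Hence, by \eqref{eq:mf} and \eqref{eq:Q},
\[
j'(t)=\sum_{x\in D_N}\big(\mu_x^t-p(\gamma_x^t)\big)\,\partial_tm_x^t+\sum_{x\in D_N}p(\gamma_x^t)=Q^t+O(N^{d-2-c})\,.
\]
At $t=-T$ we have $\gamma^t\ge T$, since $m^t\ge0$. Thus $\mu^t_x$ and $U(\gamma_x^t)$ are at most $N^{-4d}$, and $j(-T)=o(1)$. A union bound gives $\log\P(\phi\ge-T)=o(1)$ as well. Integrating over $[-T,0]$ proves \eqref{eq:PJ}.

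For \eqref{eq:nearmin}, we may replace $h$ off $D_N$ by its harmonic extension, which does not increase $\cE(h)$. Since $U$ is convex on $[0,\infty)$,
\[
J(h)\ge J(m^0)+\sum_{x\in D_N}\big(\mu_x^0-p(m_x^0)\big)(h_x-m_x^0)\,.
\]
The sum is $O(N^{d-2-c})$ by \eqref{eq:apriori}, \eqref{eq:mf} and \eqref{eq:Q}.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:pf}

From now on $m=m^0$ and $\mu=\mu^0$ refer to $\P_N^+$.

\subsection{The convergence to the Liouville profile}\label{sec:height}
We first note that a Brownian motion started in $D$ satisfies
\begin{equation}\label{eq:diverge}
\int_0^\zeta\delta(B_t)^{-2}\,\d t=\infty\qquad\text{a.s.}
\end{equation}
To see this, run it from its current position $x$ until it exits the ball of radius $\delta(x)/2$ around $x$, and repeat. Infinitely many such steps occur before $\zeta$. By scaling, their contributions to the integral dominate an i.i.d.\ sequence of positive variables.

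This gives uniqueness in \eqref{eq:liouville}. The difference $v$ of two solutions is bounded, and it solves $\Delta v=Vv$ with $V\ge c\delta^{-2}$. Thus $v(B_t)\exp(-\int_0^tV(B_s)\,\d s)$ is a bounded local martingale on $[0,\zeta)$. It tends to $0$ by \eqref{eq:diverge}, so $v=0$.

For $x\in N^{-1}\Z^d$, define
\[
w_N(x)=\frac{a_N}g\big(a_N-m_{Nx}\big)\,,\qquad\varepsilon_N=\frac g{a_N^2}\,,
\]
and let $\Delta_N=-N^2\sL$ act on functions on $N^{-1}\Z^d$. As $m\ge0$, we have $w_N\le1/\varepsilon_N$. The choice \eqref{eq:aN} gives
\begin{equation}\label{eq:aN-prop}
N^2\,\frac{a_N}g\,p(a_N)\to1\,,
\end{equation}
so that \eqref{eq:mf} reads, uniformly in $x$,
\begin{equation}\label{eq:wN}
\Delta_Nw_N=(1+o(1))\,\one_{\overline D}\,\exp\big(w_N-\tfrac12\varepsilon_Nw_N^2\big)\,.
\end{equation}
In particular, $\Delta_Nw_N\le2e^{w_N}$ everywhere, and $\Delta_Nw_N\ge\frac12e^{w_N/2}$ at the points of $\overline D$ where $w_N\ge0$.

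\smallskip\noindent{\bf I. Compactness.} By \eqref{eq:level} with $b=a_N$, together with \eqref{eq:mf} and \eqref{eq:aN-prop},
\begin{equation}\label{eq:wN-lower}
w_N\ge-C_0\qquad\text{everywhere}\,.
\end{equation}
For an upper bound, fix an open ball in $D$ of center $y$ and radius $r$, and let $b(x)=M(r^2-|x-y|^2)^{-1}$ in this ball. Then $\Delta b\le CM^{-2}b^3$. Suppose that the maximum of $w_N-b$ over the lattice points of the ball is positive, and is attained at $x$. Then $b(x)\le1/\varepsilon_N$, so $x$ is at distance at least $c/\log N$ from the boundary of the ball, and $\Delta_Nb(x)\le2\Delta b(x)$. Consequently,
\[
\tfrac12e^{b(x)/2}\le\Delta_Nw_N(x)\le\Delta_Nb(x)\le CM^{-2}b(x)^3\,,
\]
which is impossible for a large constant $M$.

Thus $w_N$ and $\Delta_Nw_N$ are locally bounded in $D$. By the interior gradient estimate for $\Delta_N$, every subsequence has a further subsequence along which $w_N$ converges locally uniformly. By \eqref{eq:wN}, any limit $w$ solves $\Delta w=e^w$ in $D$, in the sense of distributions and hence classically. It remains to verify the second condition in \eqref{eq:liouville}.

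\smallskip\noindent{\bf II. Upper bound near $\partial D$.} For $y\in D$ and $r<\delta(y)$, the function
\[
b(x)=\log\frac{(4d+8)r^2}{(r^2-|x-y|^2)^2}
\]
satisfies $\Delta b\le e^b$ for $|x-y|<r$, and blows up as $|x-y|\to r$. The maximum principle gives $w(y)\le b(y)$. Hence $w\le-2\log\delta+C$.

\smallskip\noindent{\bf III. Lower bound near $\partial D$.} We have $m\le(\max m)\,u_N$, with $u_N$ as in \S\ref{sec:mf}. Since $\R^d\setminus\overline D$ is connected, the invariance principle and transience show that $u_N(Nx)$ is bounded away from $1$, uniformly in large $N$ and in $x$ in a compact subset of $\R^d\setminus\overline D$. Combined with \eqref{eq:wN-lower}, this yields
\begin{equation}\label{eq:outside}
w_N\to\infty\qquad\text{locally uniformly in }\R^d\setminus\overline D\,.
\end{equation}

There is $R>0$ such that every $z\in\partial D$ lies on the boundary of an open ball of radius $R$ disjoint from $\overline D$. Let $y$ be the center of this ball, and let $R_1=(1+\frac1{4d})R$. Take $R'<R''<R$ with $R'^2\ge(1-\frac1d)R_1^2$. On the shell $R''\le|x-y|\le R_1$, put
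\[
q(x)=|x-y|^2-R'^2\,,\qquad b=-2\log q-M\,.
\]
There $dq\le|x-y|^2$, and therefore
\[
\Delta b=\frac{8|x-y|^2}{q^2}-\frac{4d}q\ge\frac{4|x-y|^2}{q^2}\ge4e^b
\]
for a large $M$, which does not depend on $z,R',R''$. Increasing $M$, we also have $b\le-C_0-1$ near the outer sphere.

By \eqref{eq:wN-lower} and \eqref{eq:outside}, for large $N$ we have $w_N\ge b$ near both boundary spheres. A negative minimum of $w_N-b$ over the lattice points of the shell would thus be interior. At such a point, $\Delta_Nw_N\ge\Delta_Nb\ge3e^b>3e^{w_N}$, contradicting \eqref{eq:wN}. So $w_N\ge b$ in the shell.

Let $N\to\infty$ and then $R'\uparrow R$. Choosing $z$ to be the point of $\partial D$ nearest to $x$, we get $w(x)\ge-2\log\delta(x)-C$ whenever $\delta(x)<R_1-R$. For the remaining $x$, the same bound follows from \eqref{eq:wN-lower}.

Every subsequential limit thus solves \eqref{eq:liouville}. This proves existence in Definition~\ref{def:w} and, by uniqueness, part~(a) of Theorem~\ref{thm:1}. \qed

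\subsection{The convergence to the massive field}\label{sec:clt}
Since $\Xi_N$ is linear, it suffices to consider one function $f\in C_c(\R^d)$. Let $f_N(x)=f(x/N)$. For $|s|\le1$, apply to $\P_N^+$ the area tilt
\begin{equation}\label{eq:area}
\exp\Big(\frac{sg}{a_NN^2}\,\langle f_N,\phi\rangle\Big)\,.
\end{equation}
By Lemma~\ref{lem:tilt}, the mean of the field becomes $m^{\tau_s}-\tau_s$, where
\[
\tau_s=-\frac{sg}{a_NN^2}\,Gf_N\,.
\]
By \eqref{eq:green}, these floors are $K$-admissible for some $K=K(f)$, and $\|\tau_s\|_\infty\le C|s|/a_N$. Define the response
\[
\psi_s=\frac{a_N}g\big(m^{\tau_s}-\tau_s-m\big)\,.
\]
It vanishes at infinity, and $\psi_0=0$. By Lemma~\ref{lem:convex}, the map $s\mapsto\psi_s(x)$ is convex for each $x$, and $\|\psi_s\|_\infty\le C|s|$.

\smallskip\noindent{\bf I. Linearization.} On $D_N$ we have $\gamma^{\tau_s}=m+\frac g{a_N}\psi_s$, and $m\asymp a_N$ by \eqref{eq:apriori}. Hence \eqref{eq:mf} gives
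\[
\mu^{\tau_s}-\mu=p(m)\Big(-\frac m{a_N}\psi_s+O(s^2+N^{-c})\Big)\qquad\text{on }D_N\,.
\]
In terms of $V_N=g^{-1}m\,p(m)\one_{D_N}$, this means that
\[
(\sL+V_N)\psi_s=sN^{-2}f_N+V_N\cdot O(s^2+N^{-c})\,.
\]
By the maximum principle, $0\le(\sL+V_N)^{-1}V_N\le1$. Thus, for some $c_4\in(0,\frac12)$ and uniformly on $\Z^d$,
\begin{equation}\label{eq:lin}
\psi_s=s\Psi_N+O(s^2+N^{-c_4})\,,\qquad\Psi_N:=(\sL+V_N)^{-1}\big(N^{-2}f_N\big)\,.
\end{equation}

\smallskip\noindent{\bf II. Small tilts.} Let $s_N=N^{-c_4/2}$. By convexity, for $0<|s|\le s_N$,
\[
\frac{\psi_{-s_N}}{-s_N}\le\frac{\psi_s}s\le\frac{\psi_{s_N}}{s_N}\,.
\]
Applying \eqref{eq:lin} at $\pm s_N$, we find that $\psi_s/s=\Psi_N+O(s_N)$ for all such $s$, however small.

The tilt by $e^{\lambda\Xi_N(f)}$ is \eqref{eq:area} with $s=\lambda a_NN^{1-d/2}/g$. As $d\ge3$, this is $o(s_N)$ for bounded $\lambda$. Therefore, locally uniformly in $\lambda$,
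\[
\frac{\d}{\d\lambda}\log\E_N^+\big[e^{\lambda\Xi_N(f)}\big]=N^{-\frac{d+2}2}\frac g{a_N}\langle f_N,\psi_s\rangle=\lambda N^{-d}\langle f_N,\Psi_N\rangle+o(1)\,.
\]
Part~(b) will thus follow from the convergence of Laplace transforms, once we show that
\begin{equation}\label{eq:var}
N^{-d}\langle f_N,\Psi_N\rangle\to\int f\,\cG f\,.
\end{equation}

\smallskip\noindent{\bf III. Identification of the variance.} Let $B^N$ be the random walk on $N^{-1}\Z^d$ of generator $\Delta_N$, started from $\lfloor Nx\rfloor/N$, and let $\widehat V_N(y)=N^2V_N(Ny)$. By the Feynman--Kac formula,
\[
\Psi_N(\lfloor Nx\rfloor)=\int_0^\infty E\Big[f(B_t^N)\exp\Big(-\int_0^t\widehat V_N(B_r^N)\,\d r\Big)\Big]\,\d t\,.
\]
The integrand is at most $C\min(1,t^{-d/2})$ in absolute value. The potential $\widehat V_N$ is nonnegative and vanishes off $\overline D$. By part~(a) and \eqref{eq:aN-prop}, it converges to $e^w$ locally uniformly in $D$.

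Fix $x\notin\partial D$, and couple the walks so that $B^N\to B$ locally uniformly in time, almost surely. For $t<\zeta$, the integral of $\widehat V_N$ along $B^N$ converges to $\int_0^t(e^w\one_D)(B_r)\,\d r$.

For $t>\zeta$, we claim that this integral tends to infinity. By the interior cone and exterior ball conditions, $B$ visits both $D$ and $\R^d\setminus\overline D$ in every interval $(\zeta,\zeta+\epsilon)$. So there is a rational time in $(\zeta,t)$ at which $B$ is in $D$, and after which it hits $\partial D$ before time $t$. Since $e^w\ge c\delta^{-2}$, \eqref{eq:diverge} and the Markov property give $\int_0^t(e^w\one_D)(B_r)\,\d r=\infty$. The claim follows by Fatou's lemma.

By dominated convergence, $\Psi_N(\lfloor Nx\rfloor)\to\cG f(x)$ for $x\notin\partial D$. As $|\Psi_N|\le C$, this implies \eqref{eq:var}, and proves part~(b) of Theorem~\ref{thm:1}. \qed

\subsection{The cost of the wall}\label{sec:cost}
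Define $\ell=\ell_N>0$ by $2N^2U(\ell)=\ell^2$, and put $\epsilon=g/\ell^2$. Since $U(s)=(1+O(s^{-2}))\,g\,p(s)/s$ as $s\to\infty$, we have
\begin{equation}\label{eq:ell}
\frac{\ell^2}{2g}=2\log N-\frac32\log\log N-\log\big(4\sqrt{2\pi}\,g\big)+o(1)\,,
\end{equation}
and, uniformly over $|v|\le C\log\log N$,
\begin{equation}\label{eq:Uexp}
U\big(\ell-\tfrac g\ell v\big)=(1+o(1))\,U(\ell)\,e^v\,.
\end{equation}
We will also use the elementary bound
\begin{equation}\label{eq:Uratio}
U(s')\le U(s)\,e^{-(s'^2-s^2)/(2g)}\qquad(0\le s\le s')\,,
\end{equation}
which follows by integrating $p(r+s'-s)\le p(r)e^{-(s'^2-s^2)/(2g)}$ over $r\ge s$. In view of \eqref{eq:PJ} and \eqref{eq:ell}, part~(c) is equivalent to
\begin{equation}\label{eq:goal}
N^{2-d}J(m)-\frac{\ell^2}2\Capa(D)\longrightarrow2g\int_{\partial D}\fe\,(1-\log\fe)\,\d S\,.
\end{equation}

In both directions we shift the field by the limit shape $\ell u$. For a continuous function $H=\ell u-\frac g\ell v$ of finite energy that vanishes at infinity, integration by parts gives
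\begin{equation}\label{eq:shift}
\frac12\int|\nabla H|^2=\frac{\ell^2}2\Capa(D)-g\int_{\partial D}\fe\,v\,\d S+\frac{g\epsilon}2\int|\nabla v|^2\,.
\end{equation}
The middle term is the linear tilt left by the shift, and it is carried by $\partial D$.

\smallskip\noindent{\bf I. Upper bound.} Fix $v_0\in C_c^\infty(\R^d)$, and let
\[
v=v_0-2\log\Big(1+\frac{e^{v_0/2}\,\delta}{2\epsilon}\Big)\,,\qquad H=\ell u-\frac g\ell v\,.
\]
Then $v=v_0$ off $D$, and $|v|\le C\log\log N$. In $D$ we have $\nabla v=-\epsilon^{-1}e^{v/2}\nabla\delta+O(1)$, with $|\nabla\delta|=1$ a.e. Integrating along the inward normals to $\partial D$ gives
\[
\frac1\epsilon\int_De^v\to2\int_{\partial D}e^{v_0/2}\,\d S\,,\qquad\text{and hence also}\qquad\epsilon\int|\nabla v|^2\to2\int_{\partial D}e^{v_0/2}\,\d S\,.
\]

Let $h_x$ be the average of $H$ over $N^{-1}(x+[0,1]^d)$. By Jensen's inequality, $\cE(h)\le N^{d-2}\int|\nabla H|^2$. The function $u$ is H\"older continuous, and $v$ has Lipschitz constant $O(\log N)$. So $H$ varies by at most $N^{-c}$ on each such cube. By \eqref{eq:Uexp}, and since $N^2U(\ell)=g/(2\epsilon)$,
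\[
N^{2-d}\sum_{x\in D_N}U(h_x)=\frac g{2\epsilon}\int_De^v+o(1)\,,
\]
where the cubes meeting $\partial D$ contribute $O(N^{-1}\log N)$. Combining this with \eqref{eq:shift} and \eqref{eq:nearmin}, the limit superior of the left side of \eqref{eq:goal} is at most
\[
g\int_{\partial D}\big(2e^{v_0/2}-\fe\,v_0\big)\,\d S\,.
\]
Let $v_0$ converge boundedly and a.e.\ on $\partial D$ to $2\log((\fe\vee k^{-1})\wedge k)$, and then let $k\to\infty$. This gives the upper bound in \eqref{eq:goal}.

\smallskip\noindent{\bf II. Passing to the continuum.} Divide each unit lattice cube into the $d!$ simplices determined by the order of the coordinates. Let $\widetilde m$ be the interpolation of $m$ that is affine on each simplex, and set $H(x)=\widetilde m(Nx)$. On each simplex, the partial derivatives of $\widetilde m$ are the increments of $m$ along $d$ lattice edges. The simplices that use a given edge have total volume $1$. Hence
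\[
\int|\nabla H|^2=N^{2-d}\cE(m)\,.
\]
By \eqref{eq:apriori}, we have $H\ge c\sqrt{\log N}$ on $\overline D$. Moreover, for a small $\kappa>0$, the function $U(\widetilde m)$ varies by a factor $1+o(1)$ on any ball of radius $N^\kappa$.

Cover $N\partial D$ by such balls, centered on $N\partial D$ and with bounded overlap. Each of them contains at least $cN^{\kappa d}$ points of $D_N$, and meets only $O(N^{\kappa(d-1)})$ unit cubes that intersect $N\partial D$. These cubes thus contribute an $O(N^{-\kappa})$ fraction of $\sum_{D_N}U(m_x)$, and so
\[
N^2\int_DU(H)\le(1+o(1))\,N^{2-d}\sum_{x\in D_N}U(m_x)\le C\,.
\]
For the last inequality we used $U(s)\le g\,p(s)/s$, together with \eqref{eq:apriori}, \eqref{eq:mf} and \eqref{eq:Q}. Now define $v$ by $H=\ell u-\frac g\ell v$, and apply \eqref{eq:shift}. Since $\nabla u=0$ in $D$, dropping the energy of $v$ outside $D$ leaves
\begin{equation}\label{eq:lb1}
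\begin{split}
N^{2-d}J(m)-\frac{\ell^2}2\Capa(D)\ge{}&-g\int_{\partial D}\fe\,v\,\d S\\
&+\int_D\Big(\frac12|\nabla H|^2+N^2U(H)\Big)-o(1)\,.
\end{split}
\end{equation}

\smallskip\noindent{\bf III. Lower bound.} Let $n$ be the outer normal of $D$. Let $X$ be a smooth vector field on $\overline D$ such that $|X|\le1$ and $\xi:=X\cdot n\ge c_0>0$ on $\partial D$. Put
\[
W(s)=\int_s^\infty\sqrt{2U(r)}\,\d r\,.
\]
The integrand over $D$ in \eqref{eq:lb1} is at least $N\sqrt{2U(H)}\,|\nabla H|\ge NX\cdot\nabla(W(H))$. By \eqref{eq:Uratio}, we have $W(s)\le C\sqrt{U(s)}/s$. The Cauchy--Schwarz inequality and Step~II therefore give $N\int_DW(H)\le C/\sqrt{\log N}$. By the divergence theorem, the right side of \eqref{eq:lb1} is at least
\begin{equation}\label{eq:lb2}
g\int_{\partial D}\big(\xi\,\omega_N(v)-\fe\,v\big)\,\d S-o(1)\,,\qquad\text{where}\quad\omega_N(r):=\frac NgW\big(\ell-\tfrac g\ell r\big)\,.
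\end{equation}
Here $v\le1/\epsilon$ on $\partial D$, as $H\ge0$.

The function $\omega_N$ is nonnegative and convex, with
\[
\omega_N'(r)=\Big(U\big(\ell-\tfrac g\ell r\big)\big/U(\ell)\Big)^{1/2}\,.
\]
By \eqref{eq:Uratio}, this derivative is at most $e^{r/2}$ for $r\le0$, and at least $e^{r/4}$ for $0\le r\le1/\epsilon$. The first bound and \eqref{eq:Uexp} give $\omega_N(r)\to2e^{r/2}$ for each $r$. By convexity, at each point of $\partial D$,
\[
\liminf_{N\to\infty}\ \inf_{r\le1/\epsilon}\big(\xi\omega_N(r)-\fe r\big)\ge\inf_{r\in\R}\big(2\xi e^{r/2}-\fe r\big)=2\fe\Big(1-\log\frac\fe\xi\Big)\,.
\]
The second bound gives $\omega_N(r)\ge r^2/8$ for $0\le r\le1/\epsilon$. So the integrand in \eqref{eq:lb2} is at least $-2\fe^2/c_0$, which is integrable. By Fatou's lemma, the limit inferior of the left side of \eqref{eq:goal} is at least
\[
2g\int_{\partial D}\fe\,(1-\log\fe)\,\d S+2g\int_{\partial D}\fe\log\xi\,\d S\,.
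\]

If $D$ is smooth, take $X$ to be an extension of $n$, so that $\xi=1$. If $D$ is a polytope, start from $X_0(x)=(x-x_0)/\operatorname{diam}(D)$ for some $x_0\in D$, which satisfies $X_0\cdot n\ge c_0$. Near a large compact subset of the relative interior of each facet, interpolate smoothly between $X_0$ and the normal of that facet. This keeps $|X|\le1$ and $\xi\ge c_0$, and makes $\xi=1$ outside a set of arbitrarily small surface measure. The last integral can thus be made arbitrarily small. This proves \eqref{eq:goal}, and with it part~(c) of Theorem~\ref{thm:1}. \qed

\end{document}
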